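\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\overline{\mathrm{tr}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Optimal Mixing of Langevin Dynamics from a Random Start\\ for Spherical Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a spherical mixed $p$-spin glass in dimension $n$ whose mixture satisfies $\xi''(q)(1-q)^2<1$ on $[0,1)$. We prove that Langevin dynamics, run at fixed temperature from a uniformly random point, comes within total variation distance $\eps\ge e^{-cn}$ of the Gibbs measure in time $O(\log(n/\eps))$. The same holds from the output of any Lipschitz algorithm. The condition includes temperatures at which worst-case mixing is exponentially slow, and for a class of mixtures with a continuous transition it is the whole replica-symmetric phase. The previous Markov chain guarantee in this regime required annealing and polynomial time. The condition is sharp for Lipschitz initializations: if $\xi''(q)(1-q)^2=1$ for some $q\in(0,1)$, then such initializations can be remembered for an arbitrarily long constant time.
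\end{abstract}

\tableofcontents

\section{Introduction}

Mean-field spin glasses are a basic test of when local dynamics reaches equilibrium. For the Sherrington--Kirkpatrick (SK) model, Wang \cite{Wan26} proved optimal mixing of Glauber dynamics for $\beta<1/2$, and at zero field the full range $\beta<1$ has since been settled \cite{OAI26}. These results hold from the worst initial state. With interactions of order $p\ge3$, worst-case bounds can miss most of the high-temperature phase, because exponentially rare metastable states trap the dynamics \cite{BJ24}. The physical prediction concerns a \emph{quench}: dynamics started at random and run at fixed temperature should avoid these traps and equilibrate \cite{CHS93}. We prove this for a large class of spherical models.

Let $\sigma$ be the uniform measure on $\cS=\{x\in\R^n:|x|^2=n\}$. Fix $\gamma_2,\dots,\gamma_p\ge0$, not all zero, and set
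\[
H=\sum_{k=2}^pH_k,\qquad H_k(x)=\frac{\gamma_k}{n^{(k-1)/2}}\sum_{i_1,\dots,i_k}g_{i_1\dots i_k}x_{i_1}\cdots x_{i_k},\qquad \xi=\sum_{k=2}^p\xi_k,\quad\xi_k(q)=\gamma_k^2q^k .
\]
The disorder $g$ is a standard Gaussian vector, and the temperature is absorbed into the $\gamma_k$. The Gibbs measure is $\mu\propto e^H\sigma$. Langevin dynamics is the diffusion $X_t$ on $\cS$ with generator $\Delta+\nabla H\cdot\nabla$ and semigroup $P_t$. One unit of its time is the analogue of $n$ Glauber updates.

A quench is predicted to sample from $\mu$ up to the shattering threshold, that is, whenever $\xi'(q)<q/(1-q)$ on $(0,1)$; see \cite{CHS93,BJ24,HMRW25}. The best published sampling guarantees assume the stronger condition
\begin{equation}
\xi''(q)(1-q)^2<1\qquad\text{for all }q\in[0,1).\tag{SL}\label{SL}
\end{equation}
They use algorithmic stochastic localization \cite{HMP24} or simulated annealing \cite{HMRW25}, and take polynomial time. To our knowledge, no published result shows that the quench itself samples from $\mu$ at a temperature where worst-case mixing is slow.

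An \emph{initialization} is a map $A:g\mapsto A(g)\in\cS$. A sequence of initializations is \emph{stable} if its Euclidean Lipschitz constants are bounded in $n$. Constant maps are stable. So are boundedly many steps of gradient ascent or message passing, after a modification on an exponentially unlikely set of $g$.

\begin{theorem}\label{thm:main}
Assume \eqref{SL}. There is $C=C(\xi)$, and for each $L$ there is $c=c(\xi,L)>0$, such that the following holds for all large $n$. For every $L$-Lipschitz initialization $A$, with probability at least $1-e^{-cn}$ over $g$,
\[
d_{\rm TV}\big(\delta_{A(g)}P_t,\mu\big)\le C\sqrt n\,e^{-t/C}+e^{-cn}\qquad\text{for all }t\ge0 .
\]
The same bound holds for the uniform start $\sigma P_t$.
\end{theorem}

The mixing time is therefore $O(\log(n/\eps))$ for $\eps\ge2e^{-cn}$. From a fixed point, order $\log n$ is needed already when $H=0$. Our second result shows that \eqref{SL} marks a transition of the dynamics itself. Define
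\[
Q(T)=\sup_{\text{stable }A}\ \limsup_{n\to\infty}\ \E\,[X_0\cdot X_T/n],\qquad X_0=A(g).
\]

\begin{theorem}\label{thm:sharp}
If \eqref{SL} holds, then $Q(T)\to0$ as $T\to\infty$. If $\xi''(q)(1-q)^2=1$ for some $q\in(0,1)$, then $Q(T)\ge q$ for every $T$.
\end{theorem}

\begin{example}
If $\xi''(q)(1-q)^2$ is maximal at $q=0$, as for $\xi=\beta^2(q^2/2+aq^3)$ with $0\le a\le1/3$, then \eqref{SL} reads $\xi''(0)<1$. Theorem~\ref{thm:main} then reaches the static transition.

For the pure model $\xi=\beta^2q^p$, $p\ge3$, condition \eqref{SL} is
\[
\beta<\beta_{\rm SL}=\frac12\Big(\frac{p^{p-1}}{(p-1)(p-2)^{p-2}}\Big)^{1/2},\qquad \lim_{p\to\infty}\beta_{\rm SL}=\frac e2 .
\]
For $p\ge4$, worst-case mixing is exponentially slow above the Barrat--Burioni--M\'ezard threshold \cite{BJ24}, which lies below $\beta_{\rm SL}$ and has order $(\log p)^{-1/2}$. The shattering threshold $\beta_{\rm sh}$ tends to $\sqrt e$.
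\end{example}

We do not settle the quench for $\beta_{\rm SL}\le\beta<\beta_{\rm sh}$. By Theorem~\ref{thm:sharp}, no relaxation estimate in that window can be uniform over stable initializations.

\subsection{Technical Overview}

Write $\KL$ for relative entropy and $I$ for relative Fisher information. Along the dynamics $\frac d{dt}\KL=-I$. We first bring $\KL$ from $O(n)$ down to $\eps n$, and then show that it decays exponentially.

\paragraph{Thermalization in constant time.}
After a large constant time, the law $\nu$ of the dynamics satisfies $I(\nu|\mu)\le\delta n$. We prove a deterministic structure theorem for all such measures: they are mixtures of states whose barycenters solve the Thouless--Anderson--Palmer (TAP) equation. Under \eqref{SL}, each nonzero solution is a strictly stable critical point of $H$ on its sphere, apart from $o(n)$ directions. Lipschitz maps cannot find such points, so the barycenters vanish. This determines the energy of $\nu$. A second application of the structure theorem, along stochastic localization, determines its entropy.

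\paragraph{Optimal-order log-Sobolev inequality.}
The second stage rests on the following inequality.

\begin{theorem}\label{thm:lsi}
Assume \eqref{SL}. There are $C,c>0$ such that, for large $n$ and with probability at least $1-e^{-cn}$, there is a set $\cB\subset\cS$ with $\mu(\cB)\le e^{-cn}$ and
\[
\KL(\nu|\mu)\le C\,I(\nu|\mu)+Cn\big(\nu(\cB)+e^{-cn}\big)\qquad\text{for all }\nu .
\]
\end{theorem}

As in \cite{Wan26}, we pass from Poincar\'e inequalities for tilts of $\mu$ to covariance bounds, and then to entropy by localization. Here we run these implications in a loop, backward in localization time. The constants stay bounded because of a self-improvement lemma: a sub-Gaussian bound with constant $K_0$ and error $o(n)$, together with a weak Poincar\'e inequality with \emph{any} fixed constant, bounds the covariance by $2K_0+1$. Thus all spin-glass computations are needed only to leading order.

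\subsection{Related Work}

\paragraph{Sampling and dynamics.}
For spherical models, Gheissari and Jagannath \cite{GJ19} proved a log-Sobolev inequality at sufficiently high temperature. The closest result to ours is that of Huang, Mohanty, Rajaraman and Wu \cite{HMRW25}. Under \eqref{SL} they prove weak Poincar\'e inequalities and obtain an annealing algorithm with error $e^{-\Omega(n^{1/5})}$. On bounded time intervals the quench obeys the equations of \cite{CHS93,CK93}, derived rigorously in \cite{BDG06}; their long-time limit was analyzed at sufficiently high temperature in \cite{DGM07}. Other recent work on the SK model includes \cite{BLO26,DHMR26}.

\paragraph{Methods.}
Measures of small Fisher information are the locally stationary distributions of \cite{LMRRW24}. Decomposing a measure by Gaussian observations goes back to Eldan \cite{Eld20}, and we use the localization framework of \cite{CE25} with the restriction to typical tilts from \cite{HMRW25}. The fluctuation--dissipation calculation in Section~\ref{sec:tap} is modeled on \cite{CHS93}. Proposition~\ref{prop:wells} is a version of a theorem of Huang and Sellke \cite{HS25}; we prove the form we need. Local concavity of the TAP functional along localization was proved by the Kac--Rice method in \cite{HMP24}; we need uniform constants and give a variant. Lemma~\ref{lem:hwi} follows the transport proof of the HWI inequality \cite{OV00}. A free-energy criterion for log-Sobolev inequalities in mean-field particle systems appears in \cite{BBD25}.

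\subsection{Notation}

For $a,b\in\R^n$, put $\ip ab=a\cdot b/n$ and $\|a\|=|a|/\sqrt n$. Balls in $\R^n$ refer to $\|\cdot\|$, and Lipschitz constants to $|\cdot|$. For matrices, $\tr=\frac1n\mathrm{tr}$, and $\|\cdot\|_{\rm op},\|\cdot\|_{\rm F}$ are the usual norms. We write $I(\nu|\pi)=\E_\nu|\nabla\log(d\nu/d\pi)|^2$. By approximation, densities may be taken smooth and positive. The symbol $\nabla H$ denotes the Euclidean gradient, except in generators.

For a field $y\in\R^n$, let
\[
\Phi(y)=\log\int e^{H(x)+y\cdot x}\,d\sigma,\qquad \mu_y=e^{H+y\cdot x-\Phi(y)}\sigma,\qquad m(y)=\nabla\Phi(y).
\]
Two functions of $q\in[0,1)$ recur:
\[
\theta(q)=\frac1{1-q}+(1-q)\xi''(q),\qquad\psi(q)=\frac q{1-q}-\xi'(q).
\]
Note that
\begin{equation}\label{eq:margin}
\theta(q)-2\sqrt{\xi''(q)}=\big(1-(1-q)\sqrt{\xi''(q)}\big)^2/(1-q).
\end{equation}
Under \eqref{SL}, $\psi$ increases from $0$ to $\infty$, and we set $q_t=\psi^{-1}(t)$. An event is \emph{overwhelming} if it has probability at least $1-e^{-cn}$ for some $c>0$ and all large $n$. We write $Z\approx a$ if $|Z-a|\le\eta$ is overwhelming for each $\eta>0$. Constants $C,c,C_t$ do not depend on $n$.

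\section{Preliminaries}

\subsection{Properties of the Disorder}

Condition \eqref{SL} implies $\xi(q)+q+\log(1-q)\le0$. By the Crisanti--Sommers formula and its replica-symmetry criterion \cite{Tal06,Che13}, together with Gaussian concentration,
\begin{equation}\label{eq:free}
\Phi(0)/n\approx\xi(1)/2 .
\end{equation}

Let $G_k$ be the symmetric $k$-linear form with $G_k[x,\dots,x]=H_k(x)$. By a net argument, for large $C_0$ the closed convex set
\[
\cK=\Big\{g:\ |G_k[z_1,\dots,z_k]|\le C_0n\textstyle\prod_l\|z_l\|\ \text{ for all }k\text{ and }z_l\Big\}
\]
is overwhelming. On $\cK$, in any bounded ball, $\|\nabla H\|$ and $\|\nabla^2H\|_{\rm op}$ are bounded and $\nabla^2H$ is $C/\sqrt n$-Lipschitz. We extend Lipschitz maps from $\cK$ to all $g$ by composing with the projection onto $\cK$.

\begin{lemma}\label{lem:sd}
There is an overwhelming event $\Omega\subset\cK$ on which the following holds for every fixed $j$, uniformly over vectors $z_l,x_i$ of norm at most $2$. If $M=G_k[z_1,\dots,z_{k-2},\cdot,\cdot]$ and $W_i=\nabla^2H(x_i)$, then
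\[
\tr(MW_j\cdots W_1)=\sum_{i=1}^j\gamma_k^2\prod_l\ip{z_l}{x_i}\ \tr(W_j\cdots W_{i+1})\,\tr(W_{i-1}\cdots W_1)+o(1).
\]
In particular, the spectrum of $\nabla^2H(x)$ is uniformly close in distribution to the semicircle law of variance $\xi''(\|x\|^2)$.
\end{lemma}

\begin{proof}
Fix the vectors and compress all matrices to their orthogonal complement. On $\cK$ this changes each trace by $O(1/n)$. The compressions are jointly GOE, and the off-diagonal entries of $M$ and $W_i$ have covariance $n^{-1}\gamma_k^2\prod_l\ip{z_l}{x_i}$. The identity is the moment recursion for a semicircular family, so it holds in probability, uniformly in the overlaps \cite[Section 5.4]{AGZ10}.

Its error is an $O(1/n)$-Lipschitz function of $g\in\cK$. It therefore exceeds $\eps$ on $\cK$ with probability at most $e^{-c\eps^2n^2}$. Take a union bound over a net of $e^{O(n\log n)}$ tuples, and let $\eps\to0$ and the range of $j$ grow slowly.
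\end{proof}

\subsection{Basics of Langevin Dynamics}

Let $g\in\cK$ and $\|y\|\le Y$. In this subsection and in Section~\ref{sec:tap}, $X_t,P_t,\cL$ refer to the dynamics for $\mu_y$. Put
\[
\varphi_t(x)=\E_xX_t,\qquad\lambda(x)=1+\ip x{\nabla H(x)+y}.
\]
Thus $\cL x=\nabla H(x)+y-(\lambda(x)-1/n)x$. Define matrices $R_{s,t}$ by $R_{s,s}=\mathrm{Id}$ and $\partial_tR_{s,t}=(\nabla^2H(X_t)-\lambda(X_t))R_{s,t}$.

\begin{lemma}\label{lem:flow}
\textup{(a)} The process can be realized so that, for fixed noise, $X_t$ is $C_t$-Lipschitz in $(X_0,y,g)$ and has second derivative at most $C_t/\sqrt n$ in $X_0$.

\textup{(b)} $\|\nabla\varphi_t(x)-\E_xR_{0,t}\|_{\rm F}\le C_t$.
\end{lemma}

\begin{proof}
(a) Let $O_t$ be the Brownian motion on $SO(n)$ whose action on $\cS$ has generator $\Delta$. Let $b$ be the spherical gradient of $H+y\cdot x$. Then $X_t=O_tZ_t$, where $\dot Z_t=O_t^\top b(O_tZ_t)$. The first derivatives of $b$ in $(x,y,g)$ are bounded, and its second derivative in $x$ is $O(n^{-1/2})$. Apply Gronwall's inequality.

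(b) Use instead the representation $dX=(\cL x)(X)\,dt+\sqrt2(\mathrm{Id}-XX^\top/n)\,dB$. Its derivative flow $J_t$ has mean $\nabla\varphi_t$. The drift matrix of $J_t$ differs from $\nabla^2H-\lambda$ by $O(1)$ in Frobenius norm. Its martingale part is $-\frac{\sqrt2}n\big((X\cdot dB)J+X\,dB^\top J\big)$, with quadratic variation at most $C\|J\|_{\rm F}^2\,dt/n$. Since $\|R_{0,t}\|_{\rm op}\le C_t$ and $\|J_0-\mathrm{Id}\|_{\rm F}=1$, Gronwall's inequality gives $\E\|J_t-R_{0,t}\|_{\rm F}^2\le C_t$.
\end{proof}

The Bakry--\'Emery curvature is at least $-C$. We use three standard consequences \cite[Sections 5.5--5.6]{BGL14}. Each $\delta_xP_t$ satisfies Gaussian concentration with constant $C_t$, and
\begin{equation}\label{eq:harnack}
\KL(\delta_xP_1|\mu_y)\le Cn,\qquad (P_1f(x'))^2\le e^{C|x-x'|^2}P_1(f^2)(x).
\end{equation}

\subsection{Functional Inequalities and Localization}

\begin{lemma}\label{lem:hwi}
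Let $\pi\propto e^{-V}$ on $\R^n$ or $\cS$, and let $\kappa>0$. Suppose that along all minimizing geodesics
\[
V(\exp_xv)\ge V(x)+\nabla V(x)\cdot v+\tfrac\kappa2|v|^2-D(x).
\]
Then $\KL(\nu|\pi)\le I(\nu|\pi)/(2\kappa)+\E_\nu D$.
\end{lemma}

\begin{proof}
Let $x\mapsto\exp_xv(x)$ be the optimal transport from $\nu$ to $\pi$. Since the Ricci curvature is nonnegative, $\int\pi\log\pi\ge\int\nu\log\nu+\E_\nu[\nabla\log\nu\cdot v]$ \cite[Theorem 23.14]{Vil09}. Adding the hypothesis, integrated against $\nu$, gives
\[
0\ge\KL(\nu|\pi)+\E_\nu\big[\nabla\log(\nu/\pi)\cdot v+\tfrac\kappa2|v|^2-D\big].
\]
Complete the square.
\end{proof}

Along a unit-speed geodesic of $\cS$ with direction $e$ and length $s\sqrt n$, $s\le\pi$, the function $-y\cdot x$ exceeds its tangent line by $(y\cdot x)(1-\cos s)+\sqrt n(y\cdot e)(s-\sin s)$. If $T$ is large and $\|y-Tx\|\le3\sqrt T$, this is at least $Ts^2n/10$. On $\cK$, the contribution of $H$ is at least $-Cs^2n$. Hence there is $T_0$ such that, for $T\ge T_0$, $g\in\cK$ and all $y,\nu$,
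\begin{equation}\label{eq:terminal}
\KL(\nu|\mu_y)\le I(\nu|\mu_y)+\E_\nu D^T(x,y),\qquad D^T=Cn(1+\|y\|)\,\mathbf 1\{\|y-Tx\|>3\sqrt T\}.
\end{equation}

Stochastic localization draws $x\sim\nu$ and observes $y_t=y+tx+B_t$, where $B$ is a standard Brownian motion. Let $\nu_t$ be the law of $x$ given the observations up to time $t$, and let $m^\nu_t$ be its mean. Then $d\nu_t/d\mu_{y_t}\propto d\nu/d\mu_y$. If $p^\nu_t$ is the law of $y_t$, it follows that
\begin{equation}\label{eq:chain}
\E\,I(\nu_t|\mu_{y_t})=I(\nu|\mu_y),\qquad \KL(\nu|\mu_y)=\KL(p_t^\nu|p_t^{\mu_y})+\E\,\KL(\nu_t|\mu_{y_t}).
\end{equation}
The density of $p^{\mu_y}_t$ with respect to $\mathcal N(y,t\,\mathrm{Id})$ is $\exp(\Phi(\cdot)-\Phi(y)-tn/2)$.

\section{TAP Decomposition of Locally Stationary Measures}\label{sec:tap}

The result of this section is deterministic on $\Omega$ and holds at every temperature.

\begin{proposition}\label{prop:tap}
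For all $Y,\eps>0$ there are $\delta,\bar T>0$ such that the following holds for large $n$. Let $g\in\Omega$, $\|y\|\le Y$ and $I(\nu|\mu_y)\le\delta n$. Then $x\sim\nu$ can be coupled with a random vector $m$ satisfying $\E[x|m]=m$ so that, with probability at least $1-\eps$, we have $q:=\|m\|^2<1$ and
\begin{enumerate}
\item[(a)] $\|\nabla H(m)+y-\theta(q)m\|\le\eps$;
\item[(b)] $\big|\frac1n(H_k(x)-H_k(m))-\xi_k(1)+\xi_k(q)+(1-q)\xi_k'(q)\big|\le\eps$ for each $k$;
\item[(c)] $|\psi(q)-\ip x{\nabla H(x)+y}+\xi'(1)|\le\eps$;
\item[(d)] $\|m-\varphi_T(x)\|\le\eps$, for some nonrandom integer $T\le\bar T$.
\end{enumerate}
\end{proposition}

\begin{proof}
By contradiction, it suffices to treat a sequence with $I=I(\nu|\mu_y)=o(n)$, and we may pass to subsequences. Integration by parts gives, for vector-valued $f,h$,
\begin{equation}\label{eq:ibp}
\big|\E_\nu[h\cdot\cL f+\mathrm{tr}(\nabla f\,\nabla h^\top)]\big|\le\sup|h|\ \sup\|\nabla f\|_{\rm op}\sqrt I .
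\end{equation}

\emph{Step 1: decomposition.} By \eqref{eq:ibp}, both partial derivatives of $\E\ip{\varphi_s}{\varphi_t}$ equal $-\E\,\tr(\nabla\varphi_s\nabla\varphi_t^\top)+o(1)$. Hence, along a subsequence, $\E\ip{\varphi_s}{\varphi_t}\to c(s+t)$ locally uniformly, with $c$ nonnegative and nonincreasing. Moreover
\[
\int_T^{T+1}\frac2n\E\|\nabla\varphi_t\|_{\rm F}^2\,dt\to c(2T)-c(2T+2).
\]
We can thus choose $T_n\to\infty$ slowly so that $\E\|\nabla\varphi_{T_n}\|_{\rm F}^2=o(n)$ and $\E\|\varphi_T-\varphi_{T_n}\|^2\to c(2T)-c(\infty)$ for each $T$.

Observe $\varphi_{T_n}(x)$ in Gaussian noise of standard deviation $\eta_n$ per coordinate, with $\eta_n\to0$ slowly. Also observe, in Gaussian noise of size $n^{-1/4}$, the scalars $H_k(x)/n$ and $\ip x{\varphi_t(x)}$, for a slowly growing list of rationals $t$ that exhausts $\mathbb Q_+$. Let $\nu_\omega$ be the posterior and $m$ its mean. The scalars are $O(n^{-1/2})$-Lipschitz, so
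\[
\E\,I(\nu_\omega|\mu_y)=I+\eta_n^{-2}\E\|\nabla\varphi_{T_n}\|_{\rm F}^2+o(n)=o(n).
\]
By \eqref{eq:ibp} with constant $h$, the posterior mean of $\varphi_T$ is $m+o(1)$. Its expected posterior variance is at most its mean squared distance from the observed vector. Therefore
\[
\lim_{T\to\infty}\limsup_n\E\|\varphi_T(x)-m\|^2=0,
\]
which gives (d).

Suppose that (a)--(c) fail with probability bounded below. By Markov's inequality we can select observations $\omega$ for which they still fail with probability bounded below, and for which $\nu_\omega$, renamed $\nu$, has three properties: $I=o(n)$; each listed scalar has vanishing variance; and
\begin{equation}\label{eq:pure}
\limsup_n\E_\nu\|\varphi_{T_i}-m\|^2\to0\quad\text{along some sequence }T_i\to\infty .
\end{equation}
We show that for such $\nu$ the errors in (a)--(c) vanish in probability. Below, $c$ is the limit above for this $\nu$, and $q=\lim\|m\|^2$. By \eqref{eq:pure}, $c(\infty)=q$.

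\emph{Step 2: correlation and response.} Let $X_0\sim\nu$. If $f$ is $O(n^{-1/2})$-Lipschitz, then \eqref{eq:ibp} gives $\E f(X_t)=\E f(X_0)+o(1)$. For deterministic $z$ of bounded norm and $f_t=\ip z{\varphi_t}$, it also gives $\frac d{dt}\E_\nu(f_t-f_0)^2=o(1)$. With \eqref{eq:pure}, this shows $\ip z{x-m}\to0$ in $L^2(\nu)$. By It\^o's formula and Lemma~\ref{lem:flow}(a), $\ip{X_s}{X_t}$ has conditional variance $O(1/n)$ given $X_s$, for $s\le t$. Consequently, in probability,
\[
\lambda(X_t)\to\lambda,\qquad\ip{X_s}{X_t}\to c(t-s),\qquad\ip z{X_t-m}\to0,
\]
for a constant $\lambda$.

Expand $R_{s,t}$ in its time-ordered series, whose $j$th term has norm at most $C_t^j/j!$. Lemma~\ref{lem:sd} expresses traces of products of Hessians through overlaps. Hence $\tr R_{s,t}\to r(t-s)$ for a deterministic continuous function $r$. Applying the lemma term by term gives, for $M$ as there,
\begin{equation}\label{eq:sdpath}
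\tr(MR_{0,t})=\int_0^t\gamma_k^2\prod_l\ip{z_l}{X_s}\ r(t-s)r(s)\,ds+o(1).
\end{equation}
Since that lemma is uniform, the $z_l$ may depend on $X_0$ here.

Let $v$ be a vector field with $\|v\|$ and $\|\nabla v\|_{\rm op}$ bounded. By \eqref{eq:ibp} and Lemma~\ref{lem:flow}(b),
\begin{equation}\label{eq:stein}
\E_\nu\ip{x-\varphi_T}v=\int_0^T\E\,\tr\big(R_{0,t}\nabla v(X_0)^\top\big)\,dt+o(1).
\end{equation}
The choice $v=x$ yields $r=-c'\ge0$, so $\int_0^\infty r=1-q$.

\emph{Step 3: the TAP equations.} Let $w=x-m$ and $2\le j\le k$. For deterministic $z_l$ of norm at most $1$, apply \eqref{eq:stein} to $v=G_k[z_1,\dots,z_{k-j},w^{j-1},\cdot]$, where a power denotes repeated arguments. Use \eqref{eq:sdpath} and $\ip{X_0-m}{X_s}\to c(s)-q$, and let $T=T_i\to\infty$. Since
\[
(j-1)\int_0^\infty\!\!\int_0^t(c(s)-q)^{j-2}r(s)r(t-s)\,ds\,dt=(1-q)^j,
\]
we obtain
\[
\tfrac1n\E_\nu G_k[z_1,\dots,z_{k-j},w^j]=\gamma_k^2(1-q)^j\prod_l\ip{z_l}m+o(1).
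\]
For $j=1$ the left side is zero. The binomial expansion of $H_k(m+w)$ now gives (b). That of $\ip z{\nabla H(m+w)}$, for an arbitrary sequence $z$, gives
\[
\E_\nu\nabla H(x)=\nabla H(m)+\big(\xi'(1)-\xi'(q)-(1-q)\xi''(q)\big)m+o(1).
\]
Put $\Lambda=\lambda-\xi'(1)+\xi'(q)$. Since $\|\E_\nu\cL x\|=o(1)$,
\begin{equation}\label{eq:pretap}
\nabla H(m)+y=\big(\Lambda+(1-q)\xi''(q)\big)m+o(1).
\end{equation}
Finally, multiply (b) by $k$ and sum, using $\ip x{\nabla H(x)}=\sum_kkH_k(x)/n$. This gives
\[
\Lambda=1+\ip m{\nabla H(m)+y}-q(1-q)\xi''(q)+o(1).
\]
By \eqref{eq:pretap}, $\Lambda=1+q\Lambda$. Thus $q<1$ and $\Lambda=1/(1-q)$. This is (c), and \eqref{eq:pretap} becomes (a).
\end{proof}

\section{Thermalization in Constant Time}

The goal of this section is the following result.

\begin{theorem}\label{thm:therm}
Assume \eqref{SL}. For every $\eps>0$ there is $T_1=T_1(\xi,\eps)$ such that $\KL(\delta_{A(g)}P_{T_1}|\mu)\le\eps n$ is overwhelming. For each $L$, the probability bound is uniform over $L$-Lipschitz initializations $A$.
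\end{theorem}

\subsection{Lipschitz Maps Avoid Wells}

Call $m$ a \emph{$(\gamma,\delta)$-well} if $\gamma\le\|m\|^2\le1$ and $\|\nabla H(m)-\theta m\|\le\delta$ for some
\[
2\sqrt{\xi''(\|m\|^2)}+\gamma\le\theta\le1/\gamma .
\]

\begin{proposition}\label{prop:wells}
For every mixture and every $\gamma>0$ there is $\delta>0$ with the following property. For each $L$, uniformly over $L$-Lipschitz maps $m(g)$ into the unit ball, it is overwhelming that $m(g)$ is not a $(\gamma,\delta)$-well.
\end{proposition}

\begin{proof}
Suppose that along a subsequence $m$ is a well with probability $e^{-o(n)}$. By pigeonhole and Gaussian concentration, there are then constants $q\ge\gamma$ and $\theta\in[2\sqrt{\xi''(q)}+\gamma,1/\gamma]$ such that, in probability, $\|m\|^2\to q$ and $\|\nabla H(m)-\theta m\|\le\delta+o(1)$. Constants below depend only on $\xi$ and $\gamma$; the constant $L$ enters only the $o(1)$ terms.

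For $0\le\eta\le\delta$, split $H=H^\circ+H'$ into independent Hamiltonians, where $H'_k$ has mixture $k\eta\,\xi_k$. Set
\[
\bar m=\E[m|H^\circ],\quad d=m-\bar m,\quad a^2=\E\|d\|^2,\quad W=\nabla^2H^\circ(\bar m),\quad z=\nabla H'(\bar m).
\]
By concentration, $\|d\|=a+o(1)$ and $\|\bar m\|^2=q-a^2+o(1)$. Expand $\nabla H(m)-\theta m$ around $\bar m$ and subtract its conditional mean given $H^\circ$. This gives
\begin{equation}\label{eq:lin}
(\theta-W)d=z+\mathrm{err},\qquad(\E\|\mathrm{err}\|^2)^{1/2}\le C(\delta+a^2+a\sqrt\eta)+o(1).
\end{equation}

The matrix $W$ is within $C\sqrt\eta$ of $\nabla^2H(\bar m)$ in operator norm. By Lemma~\ref{lem:sd}, for small $\delta$ its spectral projection $\Pi$ onto $(\theta-\gamma/2,\infty)$ has rank $o(n)$. As $\Pi$ depends only on $H^\circ$, the Gaussian Poincar\'e inequality gives $\E\|\Pi d\|^2+\E\|\Pi z\|^2=o(1)$. Pairing \eqref{eq:lin} with $d$ yields $a\le C(\sqrt\delta+a^2)+o(1)$, uniformly in $\eta\le\delta$. For each $n$, $a$ is continuous in $\eta$ and vanishes at $\eta=0$. Hence $a\le C\sqrt\delta$ throughout. From now on take $\eta=\delta$.

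Let $\chi$ be the Stieltjes transform at $\theta$ of the semicircle law of variance $\xi''(q)$. Then $\theta=1/\chi+\xi''(q)\chi$ and $\xi''(q)\chi^2\le1-c$. Given $H^\circ$, the vector $z$ is centered Gaussian with covariance $\delta\sum_kk\xi_k'(\|\bar m\|^2)\,\mathrm{Id}$ plus a rank-one term. Inverting \eqref{eq:lin} off the range of $\Pi$, we get
\[
\E\ip zd=\delta\chi\,(\xi'(q)+q\xi''(q))+O(\delta^{3/2})+o(1).
\]
On the other hand, $\E[H_k'|g]=k\delta H_k$ and $\E H'(\bar m)=0$. A Taylor expansion of $H'$ therefore gives
\[
\E\ip zd+O(\delta^{3/2})+o(1)=\tfrac1n\E H'(m)=\delta\,\E\ip m{\nabla H(m)}=\delta\theta q+O(\delta^2)+o(1).
\]
Comparing the two, $q/\chi-\chi\xi'(q)=O(\sqrt\delta)$. But $\xi'(q)\le q\xi''(q)$, so the left side is at least $cq/\chi$. This is impossible for small $\delta$.
\end{proof}

\subsection{From Energy to Entropy}

\begin{proposition}\label{prop:entropy}
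Assume \eqref{SL}. For every $\eps>0$ there is $\delta>0$ such that, for large $n$ and $g\in\Omega$, the conditions
\[
\Phi(0)/n\le\xi(1)/2+\delta,\qquad I(\nu|\mu)\le\delta n,\qquad\max_k\E_\nu|H_k/n-\xi_k(1)|\le\delta
\]
imply $\KL(\nu|\mu)\le\eps n$.
\end{proposition}

\begin{proof}
Take a sequence with $\delta\to0$ and localize $\nu$ from $y=0$. For each $t$, we have $\E I(\nu_t|\mu_{y_t})=o(n)$ and $\ip x{\nabla H(x)+y_t}\to\xi'(1)+t$. Apply Proposition~\ref{prop:tap} to $\nu_t$. Part (c) gives $q\to q_t$, so Jensen's inequality yields $\E\|m_t^\nu\|^2\le q_t+o(1)$.

Fix $T\ge T_0$. By \eqref{eq:terminal}, $\E\KL(\nu_T|\mu_{y_T})=o(n)$. By \eqref{eq:chain} and Girsanov's theorem,
\[
\KL(\nu|\mu)=\frac12\int_0^T\E|m_t^\nu|^2dt-\E\big[\Phi(y_T)-\Phi(0)-Tn/2\big]+o(n).
\]
Since $\|y_T\|^2\to T+T^2$, Laplace's method gives $\frac1n\log\int e^{y_T\cdot x'}d\sigma(x')\to T-\frac12\log(1+T)$. A sample from $e^{y_T\cdot x'}\sigma$, normalized, lies within $O(T^{-1/2})$ of $x$ on average. Jensen's inequality thus shows
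\[
\E\Phi(y_T)/n\ge T-\tfrac12\log(1+T)+\xi(1)-C/\sqrt T-o(1).
\]
Altogether,
\[
\frac{\KL(\nu|\mu)}n\le\frac12\int_0^T\Big(q_t-\frac t{1+t}\Big)dt-\frac{\xi(1)}2+\frac C{\sqrt T}+o(1).
\]
The integrand is nonnegative. Its integral over $[0,\infty)$ is the area between the graphs of $q/(1-q)$ and $\psi(q)$, which is $\xi(1)$. Let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:therm}]
Take $\delta_1$ from Proposition~\ref{prop:entropy} and choose $\gamma\ll\delta_1$. Take $\delta_2$ from Proposition~\ref{prop:wells} for this $\gamma$. Take $\delta_3\le\delta_1$ and $\bar T$ from Proposition~\ref{prop:tap}, with tolerance $\eps'\ll\min(\gamma,\delta_2)$.

Write $\nu^s=\delta_AP_s$. By \eqref{eq:harnack}, $\int_1^\infty I(\nu^s|\mu)\,ds\le Cn$. Put $T_1=1+2C/\delta_3$. For fixed noise, $s\le T_1$ and $T\le\bar T$, the map $g\mapsto\varphi_T(X_s)$ is Lipschitz on $\cK$ by Lemma~\ref{lem:flow}(a). By Proposition~\ref{prop:wells} and Markov's inequality, it is overwhelming that some $s\in[1,T_1]$ satisfies
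\[
I(\nu^s|\mu)\le\delta_3n,\qquad\nu^s\big(\varphi_T(x)\text{ is a }(\gamma,\delta_2)\text{-well}\big)\le1/n\quad\text{for all integers }T\le\bar T .
\]
Apply Proposition~\ref{prop:tap} to $\nu^s$. Part (c) keeps $q$ away from $1$, and \eqref{SL} bounds \eqref{eq:margin} away from $0$. If $q\ge2\gamma$, parts (a) and (d) would therefore make $\varphi_T(x)$ a well. So $q<2\gamma$ with probability at least $1-2\eps'$, and (b) gives $\E_{\nu^s}|H_k/n-\xi_k(1)|\le C\gamma$. Now apply \eqref{eq:free}, Proposition~\ref{prop:entropy} and the monotonicity of $\KL(\nu^s|\mu)$.
\end{proof}

\section{Optimal-Order Log-Sobolev Inequality}

We assume \eqref{SL} and prove Theorem~\ref{thm:lsi}. Unless stated otherwise, probabilities refer to the joint law of $g$, $x\sim\mu$ and $y_t=tx+B_t$. Define the \emph{sub-Gaussian defect}
\[
D_K(y)=\sup_{v\in\R^n}\Big\{\Phi(y+v)-\Phi(y)-m(y)\cdot v-\frac K2|v|^2\Big\}\in[0,2n/K].
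\]
The variational formula for entropy gives, for all $\nu$ and $v$,
\begin{equation}\label{eq:dv}
v\cdot(\E_\nu x-m(y))\le\KL(\nu|\mu_y)+\tfrac K2|v|^2+D_K(y).
\end{equation}

\subsection{Sub-Gaussianity to Leading Order}

\begin{proposition}\label{prop:macro}
There are $K_0,\delta_0>0$ and $\eps_n\to0$ such that, for each $t\in[0,T_0]$, it is overwhelming that $D_{K_0}(y)\le\eps_nn$ whenever $\|y-y_t\|\le\delta_0$. Moreover $\|m(0)\|\approx0$.
\end{proposition}

\begin{proof}
\emph{Step 1: typical values.} Under the weight $e^{H(x)-n\xi(1)/2}$, the variable $H_k(x)$ is Gaussian with mean and variance $n\xi_k(1)$. So \eqref{eq:free} gives $H_k(x)/n\approx\xi_k(1)$. Also $\ip{y_t}x\approx t$ and $\|y_t\|^2\approx t+t^2$.

By Markov's inequality, it is overwhelming that a given overwhelming event has conditional probability $1-e^{-cn}$ given $g$ and $(y_s)_{s\le t}$. The conditional law of $x$ is $\mu_{y_t}$, and
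\begin{equation}\label{eq:tilt}
d\mu_y/d\mu_{y_t}\le e^{2n\|y-y_t\|}.
\end{equation}
Hence the event also has exponentially small failure probability under every $\mu_y$ with $y$ in a small ball around $y_t$.

Apply Proposition~\ref{prop:tap} to $\nu=\mu_y$, with tolerance $o(1)$. For each $\eta>0$, overwhelmingly, part (c) gives $|q-q_t|\le\eta$ with probability $1-o(1)$, for all $y$ in a small enough ball. In particular $\|m(y_t)\|^2\le q_t+\eta$ is overwhelming, uniformly in $t\le T_0$, and $\|m(0)\|\approx0$. By It\^o's formula, $\Phi(y_t)-\Phi(0)$ equals $\frac12\int_0^t(n+|m(y_s)|^2)\,ds$ plus a martingale of quadratic variation at most $nt$. Thus, for $t>0$, overwhelmingly the conditional density of $y_t$ given $g$, evaluated at $y_t$, is at most
\begin{equation}\label{eq:dens}
(2\pi et)^{-n/2}\exp\Big(-\frac n2\int_0^t(1-q_s)\,ds+\eta n\Big).
\end{equation}

\emph{Step 2: continuation in $t$.} Let $F(m)=H(m)-\frac n2\int_0^{\|m\|^2}\theta$, so that $\nabla F=\nabla H-\theta(\|m\|^2)m$. Write $m_t=m(y_t)$. For constants $\kappa,\rho>0$ independent of $t\le T_0$, we prove:
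\begin{enumerate}
\item[(i)] $\|m_t\|^2\approx q_t$ and $\ip x{m_t}\approx q_t$;
\item[(ii)] overwhelmingly, $\nabla^2F\preceq-\kappa\,\mathrm{Id}$ on the ball of radius $\rho$ around $m_t$.
\end{enumerate}
For $t=0$, (i) is known. Since $\lambda_{\max}(\nabla^2H(0))\approx2\sqrt{\xi''(0)}<\theta(0)$, the Hessian bound holds on a fixed ball around the origin. So (ii) follows from (i) whenever $q_t$ is below a small constant $q_*$.

Suppose (i) and (ii) hold at time $s\le t$, where $q_t-q_s\le\rho^2/16$. Apply Step 1, including the event that $\ip x{m_s}$ is close to $q_s$. As $\E[x|m]=m$, Jensen's inequality transfers this closeness to $\ip m{m_s}$. We obtain $\delta=\delta(t)\in(0,1)$ such that, overwhelmingly, for all $y$ within $4\delta$ of $y_t$, the vector $m$ of Proposition~\ref{prop:tap} satisfies
\[
\|m-m_s\|^2=q-2\ip m{m_s}+\|m_s\|^2\le\rho^2/4
\]
with probability $1-o(1)$. By part (a) and strong concavity, $m$ is within $o(1)$ of the unique solution $m^*(y)$ of $\nabla F=-y$ in the ball of (ii). Hence $m(y)=m^*(y)+o(1)$, and $m^*$ is $1/\kappa$-Lipschitz.

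For $\|v\|\le2\delta$, integrate this estimate along the segment from $y$ to $y+v$. For larger $v$, use $\Phi(y+v)-\Phi(y)-m(y)\cdot v\le2\sqrt n|v|$. The result is
\begin{equation}\label{eq:local}
D_K(y)=o(n)\quad\text{for }\|y-y_t\|\le2\delta,\qquad K=\max(1/\kappa,2/\delta).
\end{equation}
This gives $\|m_t\|^2\approx q_t$, and a Chernoff bound gives the rest of (i).

\emph{Step 3: the Hessian.} It remains to prove (ii) at time $t$ when $q=q_t\ge q_*$. Put $u=1-q$, and evaluate $\xi$ and its derivatives at $q$. Let $\nabla_\perp$ denote the gradient orthogonal to $m$. By Proposition~\ref{prop:tap}(b) and the equation $\nabla F=-y_t$, the point $m=m^*(y_t)$ satisfies
\begin{equation}\label{eq:values}
\|m\|^2\approx q,\qquad H_k(m)/n\approx\xi_k+u\xi_k',\qquad\|\nabla_\perp H(m)\|^2\approx t+t^2-t^2/q=w\xi',
\end{equation}
where $w=tu/q=1-u\xi'/q$. Let $\mathcal M$ be the set of $m$ satisfying \eqref{eq:values} within $\eta$ and having $\lambda_{\max}(\nabla^2F(m))>-2\kappa$. By the area formula, the probability that $m^*(y_t)\in\mathcal M$ is at most $e^{-cn}$ plus the product of \eqref{eq:dens} and
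\[
\E\Big[\mathbf 1_\Omega\int_{\mathcal M}|\det\nabla^2F(m)|\,dm\Big].
\]
For fixed $m$, the $H_k(m)$, the $\nabla_\perp H_k(m)$ and the transverse Hessian are independent. The semicircle law of variance $\xi''$ has Stieltjes transform $u$ at $\theta(q)$. Leaving aside the Hessian condition, the exponential rates of the factors are at most the following, up to $o_\eta(1)$:
\[
\begin{array}{ll}
\text{density \eqref{eq:dens}}&-\frac12\log(2\pi et)+\frac12\log u+\frac12(\xi+u\xi'),\\[2pt]
\text{volume of the shell}&\frac12\log(2\pi eq),\\[2pt]
\text{determinant, by Lemma~\ref{lem:sd}}&-\log u+\frac12u^2\xi'',\\[2pt]
\text{values of the }H_k(m)&-\frac12\xi-u\xi'-\frac12u^2(\xi''+\xi'/q),\\[2pt]
\text{norm of }\nabla_\perp H(m)&-\frac12(w-1-\log w).
\end{array}
\]
These sum to zero. So it suffices to show that, conditionally on the values in \eqref{eq:values}, the Hessian condition has probability at most $e^{-c_1n}$, with $c_1$ independent of small $\eta$.

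Splitting off the radial direction, write
\[
\nabla^2F(m)=\begin{pmatrix}a&b^\top\\ b&W-\theta(q)\end{pmatrix}.
\]
Here $W$ is a GOE matrix of variance $\xi''$, independent of $b$ and of the conditioning. By homogeneity,
\[
a=\sum_k\frac{k(k-1)H_k(m)}{nq}-\theta(q)-2q\theta'(q),\qquad b=\sum_k\frac{(k-1)\nabla_\perp H_k(m)}{|m|}.
\]
Use \eqref{eq:values}, and regress $b$ on $\nabla_\perp H(m)$. Up to $o_\eta(1)$ and Gaussian fluctuations,
\[
a=(3q+u)\xi''-uq\xi'''-\frac1u-\frac{2q}{u^2},\qquad|b|^2=q\xi'''+\xi''-u\xi''^2 .
\]
With $\alpha=u^2\xi''<1$, the limiting Schur complement is
\[
a+u|b|^2=-(1-\alpha)(1+q-\alpha)/u^2<0 .
\]
This and the margin \eqref{eq:margin} are bounded away from zero for $q\in[q_*,q_{T_0}]$. They remain so after a small uniform shift of $\theta$ by $2\kappa$. Gaussian concentration of $\lambda_{\max}(W)$, of $|b|$ and of the resolvent quadratic form gives the required bound $e^{-c_1n}$. The Lipschitz bound on $\nabla^2F$ now yields (ii), with uniform $\rho$. Finitely many continuation steps reach any $t\le T_0$.

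\emph{Step 4: uniformity.} If $|t'-t|\le\delta(t)^2/9$, then $\|y_{t'}-y_t\|\le\delta(t)$ is overwhelming. Cover $[0,T_0]$ by finitely many such intervals and apply \eqref{eq:local}.
\end{proof}

\subsection{The Covariance Estimate}

\begin{lemma}\label{lem:cov}
Fix $Y,C_1,c_1,K_0>0$ and $\eps_n\to0$. Suppose that $g\in\cK$, $\|y\|\le Y$, $D_{K_0}(y)\le\eps_nn$, and
\begin{equation}\label{eq:wpi}
\Var_{\mu_y}f\le C_1\E_{\mu_y}|\nabla f|^2+e^{-c_1n}(\sup f-\inf f)^2\qquad\text{for all }f .
\end{equation}
Then $\nabla^2\Phi(y)\preceq(2K_0+1)\mathrm{Id}$ for all large $n$.
\end{lemma}

\begin{proof}
Expectations and the semigroup refer to $\mu_y$. Let $\ell=e\cdot x$ with $|e|=1$, and let $T=C_1\log2$. Put
\[
f=\int_0^TP_t\ell\,dt,\quad h=-\cL f=\ell-P_T\ell,\quad a=\E[\nabla\ell\cdot\nabla f]=\E[\ell h],\quad b=\E[\nabla h\cdot\nabla f]=\E h^2 .
\]
The spectral theorem gives $b\le a$. By Lemma~\ref{lem:flow}(a), $|\nabla f|\le C_T$, and both $\nabla\ell\cdot\nabla f$ and $\nabla h\cdot\nabla f$ are $C_T/\sqrt n$-Lipschitz.

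Let $\Psi_s$ be the flow of $\sqrt n\,\nabla f$, and let $\nu$ be the image of $\mu_y$ under $\Psi_s$. Points move by at most $C_Ts\sqrt n$. Differentiating along the flow therefore gives
\[
\E_\nu\ell-\E\ell=\sqrt n\,(as+O(s^2)),\qquad\E\,h(\Psi_sx)=\sqrt n\,(bs+O(s^2)).
\]
By Liouville's formula,
\[
\KL(\nu|\mu_y)=\sqrt n\int_0^s\E\,h(\Psi_rx)\,dr=n\,(bs^2/2+O(s^3)).
\]
Apply \eqref{eq:dv} with $v=s\sqrt n\,e$ and use $b\le a$. We get $a\le K_0+2\eps_n/s^2+C_Ts$. Taking $s\to0$ slowly gives $a\le K_0+o(1)$.

By \eqref{eq:wpi}, $\Var(P_{T/2}\ell)\le\frac12\Var\ell+4ne^{-c_1n}$. Since $\Var\ell=a+\Var(P_{T/2}\ell)$, we conclude that $\Var\ell\le2K_0+o(1)$.
\end{proof}

\subsection{Log-Sobolev Inequality via Localization}

\begin{lemma}\label{lem:step}
If $\tau\le1/(2K)$ and $\nu$ is localized from the field $y$, then
\[
\KL(\nu|\mu_y)\le2\,\E\,\KL(\nu_\tau|\mu_{y_\tau})+2\,\E D_K(y_\tau).
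\]
\end{lemma}

\begin{proof}
The measure $p_\tau^{\mu_y}$ has potential $|\cdot-y|^2/(2\tau)-\Phi$. This satisfies Lemma~\ref{lem:hwi} with $\kappa=1/(2\tau)$ and $D=D_K$. The relative Fisher information of $p_\tau^\nu$ is $\E|m_\tau^\nu-m(y_\tau)|^2$. Optimizing \eqref{eq:dv} over $v$ bounds it by $2K\,\E[\KL(\nu_\tau|\mu_{y_\tau})+D_K(y_\tau)]$. Insert the resulting estimate into \eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
Let $K=2K_0+1$. Choose an integer $J$ with $\tau=T_0/J\le1/(2K)$, and let $t_j=j\tau$. We show by downward induction on $j$ that, for some $\delta_j\in(0,1)$, it is overwhelming that $D_K$ vanishes on the ball of radius $\delta_j$ around $y_{t_j}$.

Suppose this holds for all indices above $j$, and set $\delta'=\min(1,\delta_{j+1},\dots,\delta_J)$. Define
\[
b_j(x)=\E\Big[\sup_{\|v\|\le\delta'}\Big(\sum_{i>j}D_K(y_{t_i}+v)+D^{T_0}(x,y_{T_0}+v)\Big)\ \Big|\ g,x,y_{t_j}\Big].
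\]
Let $y=y_{t_j}+v$ with $\|v\|\le\delta'$. Localization from $y$ produces the same future path shifted by $v$. Iterating Lemma~\ref{lem:step} and finishing with \eqref{eq:terminal} and \eqref{eq:chain}, we find
\begin{equation}\label{eq:defective}
\KL(\nu|\mu_y)\le2^J\big(I(\nu|\mu_y)+\E_\nu b_j\big)\qquad\text{for all }\nu .
\end{equation}

The quantity inside $b_j$ vanishes overwhelmingly and has second moment $O(n^2)$. By Markov's inequality, overwhelmingly $\E_{\mu_{y_{t_j}}}b_j\le e^{-cn}$. By \eqref{eq:tilt}, there is $\delta\le\min(\delta',\delta_0)$ such that $\E_{\mu_y}b_j\le e^{-cn/2}$ whenever $\|y-y_{t_j}\|\le\delta$.

Apply \eqref{eq:defective} to $\nu=(1+f/2)\mu_y$, where $f$ has mean zero and oscillation at most $1$. This gives \eqref{eq:wpi} throughout that ball. Proposition~\ref{prop:macro} and Lemma~\ref{lem:cov} then give $\nabla^2\Phi\preceq K\,\mathrm{Id}$ there.

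Now let $\|y-y_{t_j}\|\le\delta/2$. For $\|v\|\le\delta/2$, Taylor's formula bounds $\Phi(y+v)-\Phi(y)-m(y)\cdot v$ by $K|v|^2/2$. For larger $v$, Proposition~\ref{prop:macro} bounds it by $K_0|v|^2/2+\eps_nn\le K|v|^2/2$. Hence $D_K(y)=0$. This completes the induction, with $\delta_j=\delta/2$ and the same $K$.

At $j=0$ we have $0\le b_0\le Cn$ and, overwhelmingly, $\E_\mu b_0\le e^{-cn}$. The theorem follows from \eqref{eq:defective} with $\cB=\{b_0>e^{-cn/2}\}$.
\end{proof}

\section{Optimal Mixing and Sharpness}

\subsection{Optimal Mixing of Langevin Dynamics}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\cB$ and $c$ from Theorem~\ref{thm:lsi}. Apply Theorem~\ref{thm:therm} with $\eps=c/8$, and write $\nu^t=\delta_AP_t$.

For $t\ge0$, let $\Gamma_t=\{P_{t+1}\mathbf 1_\cB\le e^{-cn/2}\}$. By stationarity, $\mu(\Gamma_t^c)\le e^{-cn/2}$. The entropy inequality gives
\[
\nu^{T_1}(\Gamma_t^c)\le\frac{\eps n+\log2}{cn/2}\le\frac12 .
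\]
By \eqref{eq:harnack}, there is $r>0$ such that $P_{t+1}\mathbf 1_\cB\le e^{-cn/8}$ on the $r$-neighborhood of $\Gamma_t$. By Gaussian concentration, that neighborhood has $\nu^{T_1}$-measure at least $1-e^{-c'n}$. So $\nu^t(\cB)$ is exponentially small, uniformly over $t\ge T_1+1$. For such $t$, Theorem~\ref{thm:lsi} gives
\[
\frac d{dt}\KL(\nu^t|\mu)\le-\frac1C\KL(\nu^t|\mu)+e^{-c''n}.
\]
Gronwall's and Pinsker's inequalities prove the bound. Neither $T_1$ nor $C$ depends on $L$. For the uniform start, average over constant initializations and use Markov's inequality.
\end{proof}

\subsection{Sharpness for Stable Initializations}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Assume \eqref{SL}. By Theorem~\ref{thm:therm}, Proposition~\ref{prop:macro} at $t=0$ and \eqref{eq:dv}, overwhelmingly $\|\varphi_T(A)\|\le\sqrt{2K_0\eps}+\eps$ for all $T\ge T_1(\xi,\eps)$. Hence $Q(T)\to0$.

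For the converse, we may take $q$ to be the largest root. By \eqref{eq:margin}, $\theta(q)=2\sqrt{\xi''(q)}$, while $\theta(q')>2\sqrt{\xi''(q')}$ for $q'>q$. Fix a small $\gamma>0$. We choose in turn $\delta$ small, $\Lambda$ large, $\eps$ small and $T_1$ large.

\emph{Step 1: an approximate TAP solution.} We use the incremental message passing algorithm of \cite{EMS21}. For a large integer $k$, let $\eta=q/(k+1)$, $s_j=(j+1)\eta$ and $u_j=\big(\eta/(\xi'(s_{j-1})-\xi'(s_{j-2}))\big)^{1/2}$. Start from $z_0=0$ and an independent seed $v_0\sim\mathcal N(0,\eta\,\mathrm{Id})$, and iterate
\[
z_{j+1}=\nabla H(v_j)-\sum_{i=1}^j\xi''(s_{i-1})(u_i-u_{i+1}\mathbf 1_{i<j})v_{i-1},\qquad v_{j+1}=v_j+u_{j+1}(z_{j+1}-z_j).
\]
State evolution \cite{E​MS21} states that the $z_j$ are asymptotically jointly Gaussian and independent of $v_0$, with $\ip{z_{i+1}}{z_{j+1}}-\xi'(\ip{v_i}{v_j})\to0$. By induction, the vectors $e_0=v_0/\sqrt\eta$ and $e_l=(v_l-v_{l-1})/\sqrt\eta$ are asymptotically orthonormal. So $m=v_k$ has $\|m\|^2\to q$.

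In $\nabla H(m)$, the increment $v_l-v_{l-1}$, $1\le l\le k$, has the uniformly bounded coefficient
\[
\frac1{u_l}+\sum_{i=l+1}^k\xi''(s_{i-1})(u_i-u_{i+1}\mathbf 1_{i<k}).
\]
As $k\to\infty$ with $s_l$ converging in $(0,q)$, this Riemann sum tends to $2\sqrt{\xi''(q)}$. The remaining terms have norm $O(\sqrt\eta)$. Hence, for large $k$, $\|\nabla H(m)-\theta(q)m\|\le\delta$ with probability tending to one.

\emph{Step 2: constrained relaxation.} Let $\Pi$ be the projection onto $V=\mathrm{span}(v_0,\dots,v_k)$, and set
\[
U(x)=H(x)-\frac{\Lambda n}2\sum_l\ip{x-m}{e_l}^2,\qquad y(x)=\nabla(U-H)(x)=-\Lambda\,\Pi(x-m)+o(1).
\]
Run Langevin dynamics for $U$ from a fixed point, for a uniformly random time in $[1,T_1]$. For fixed seeds, the output $x$ is Lipschitz in $g\in\cK$, as in Lemma~\ref{lem:flow}(a). Given $g$, $v_0$ and the running time, its law $\nu$ has Fisher information at most $C_{\Lambda,k}\,n/T_1$ relative to the Gibbs measure of $U$, on average.

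Observe the overlaps $\ip x{e_l}$ in Gaussian noise of size $n^{-1/4}$. This costs $o(n)$ in Fisher information and fixes $y=y(x)$ up to $o(1)$. Proposition~\ref{prop:tap} therefore applies to the posteriors. With probability $1-O(\eps)$ it gives a vector $m'$, with $q'=\|m'\|^2$, such that
\begin{equation}\label{eq:conv}
\nabla H(m')+y=\theta(q')m'+O(\eps),\qquad y=-\Lambda\,\Pi(m'-m)+o(1).
\end{equation}
Moreover, $m'$ is within $O(\eps)$ of one of finitely many Lipschitz functions of $g$, namely $\varphi_T(x)$ computed in the field $y(x)$.

Since $\ip y{m'-m}\le o(1)$, \eqref{eq:conv} gives $\theta(q')(q'-\sqrt{qq'})\le C$. Thus $\theta(q')$ and $\|y\|$ are bounded independently of $\Lambda$ and $k$, and $\Pi m'=m+O(1/\Lambda)$.

\emph{Step 3: the constraint exerts almost no force.} For $w\in V^\perp$, let $\tilde H(w)=H(m+w)-H(m)-\nabla H(m)\cdot w$. Gradients at points of $V$ involve only the part of $H$ of degree at most one in $V^\perp$. Conditionally on the iterates and their gradients, $\tilde H$ is therefore a Gaussian Hamiltonian with mixture $\xi(q+r)-\xi(q)-\xi'(q)r$, up to $o(1)$ in its coefficients. Condition also on the rest of $g$ and on the seeds.

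For $d=(\mathrm{Id}-\Pi)m'$, equation \eqref{eq:conv} gives
\[
\nabla\tilde H(d)=\theta(q+\|d\|^2)\,d+O(\delta+\eps+1/\Lambda).
\]
If $\|d\|\ge\gamma$, then $\theta(q+\|d\|^2)$ exceeds $2\sqrt{\xi''(q+\|d\|^2)}$ by a constant depending on $\gamma$. The Lipschitz approximation of $d$ would then be a well of $\tilde H$, which Proposition~\ref{prop:wells} excludes. So $\|m'-m\|\le C\gamma$ with probability $1-O(\eps)$, and \eqref{eq:conv} gives $\|y\|\le C\gamma$ on that event. Taking $\eps\ll\gamma^2/\Lambda^2$, we conclude that on average
\[
I(\nu|\mu)\le C\gamma^2n,\qquad\E_\nu\ip xm=q+O(\gamma).
\]

Return to the dynamics for $\mu$, started from $\nu$. By \eqref{eq:ibp} and the Cauchy--Schwarz inequality,
\[
\E\ip{X_0}{X_T}\ge\E\|\varphi_{T/2}(x)\|^2-C_T\gamma\ge\E\|\E_\nu x\|^2-C_T\gamma\ge q-C_T\gamma .
\]
Restrict to $\|v_0\|\le1$, which is overwhelming, and fix seeds that attain this average. This gives a stable initialization. Letting $\gamma\to0$ proves $Q(T)\ge q$.
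\end{proof}

\section*{Statement on AI Use}

This paper, including its proofs, was produced by an AI system.

\end{document}
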